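\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Dimensions of Joints of Lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{obs}[thm]{Observation}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\mdim}{mdim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\maketitle

\begin{abstract}
A \emph{joint} in $\R^n$ is a point where $n$ lines with independent directions meet. We bound from below the algorithmic information that a joint shares with one of its lines. As a consequence, for every $n$, $\alpha$ and $t$, we determine how small the Hausdorff dimension of a family of lines can be if it contains a non-degenerate $\alpha$-dimensional bundle through each point of a $t$-dimensional set. This is a fractal analogue, in every dimension, of the Guth--Katz incidence theorem. We also find the optimal exponent in the Bourgain--He projection theorem for projections onto hyperplanes. The proofs combine the planar theorem of Ren and Wang with Mann's theorem on sumsets, which we apply to sets of precisions.
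\end{abstract}

\section{Introduction}

The effective Hausdorff dimension $\dim(z)$ of a point $z\in\R^n$ is the rate at which its binary expansion accumulates algorithmic information. The point-to-set principle~\cite{LL} turns lower bounds on this quantity into lower bounds on the Hausdorff dimension of sets. Points on lines have been the main test of this method, because of their connection with the problems of Kakeya and Furstenberg.

Let $L_{a,b}$ be the line with slope $a$ and intercept $b$, and write $d=\dim(a,b)$ and $s=\dim^{a,b}(x)$. In the plane, N.~Lutz and Stull~\cite{LS1} proved that
\[\dim(x,ax+b)\geq s+\min\{d,s\}\,.\]
In their study of dimension spectra~\cite{LS2}, they asked what can be said when $a,b\in\R^{n-1}$. Stull~\cite{Stu} has since shown that the spectrum of every planar line contains a unit interval, and the theorem of Ren and Wang~\cite{RW} replaces $\min\{d,s\}$ by the sharp value $\min\{d,(d+s)/2,1\}$. The Kakeya conjecture, which concerns $s=1$, was proved in $\R^3$ by Wang and Zahl~\cite{WZ}, and a recent manuscript of OpenAI is reported to settle it in all dimensions (see~\cite{Kul}).

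For $s<1$ much less is known. When there is a line in every direction, so that $d=n-1$, the Furstenberg set conjecture in $\R^n$ (see~\cite{Zha}) predicts the exponent $(d+(n+1)s)/2$. To reach it one must gain $s/2$ in each of the $n-1$ directions transverse to the line. A reduction to the plane gains it only once.

This paper obtains the gain in many directions at once when the point is a joint. For $0<\alpha\leq n-1$, put $q=n-\lceil\alpha\rceil$ and
\begin{align*}
\psi(\alpha,s)&=\min\{\alpha+s,\lceil\alpha\rceil\}+(q-1)s\,,\\
\Psi(\alpha,t)&=\min\left\{t,\ \frac{\alpha+qt}{q+1},\ \frac{\lceil\alpha\rceil+(q-1)t}{q}\right\}.
\end{align*}
Suppose that a joint $z$ has dimension at least $s$ relative to each of its $n$ lines, and that the slope of one line has dimension at least $\alpha$ relative to $z$. Theorem~\ref{thm:point} shows that $z$ and this line have mutual dimension at least $\psi(\alpha,s)$. It also gives $\dim(z)\geq(d+(n+1)s)/2$ when $d\leq 2-s$, and weaker bounds for larger $d$.

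Call a Borel probability measure $\nu$ on the set of directions in $\R^n$ \emph{$\alpha$-spanning} if there are $C,\kappa>0$ such that
\begin{equation}\label{eq:span}
\nu\{e:\angle(e,e_0)\leq\rho\}\leq C\rho^\alpha\quad\text{and}\quad\nu\{e:\angle(e,V)\leq\rho\}\leq C\rho^\kappa
\end{equation}
for every direction $e_0$, hyperplane $V$ and $\rho>0$. The exponent $\kappa$ may be arbitrarily small, and it does not appear in our conclusions. Let $E\subseteq\R^n$ have Hausdorff dimension at least $t$. If a family $\cL$ of lines contains an $\alpha$-spanning bundle through each point of $E$, then Theorem~\ref{thm:lines} gives
\[\dim_H\cL\geq\alpha+\Psi(\alpha,t)\,.\]
If $E$ is analytic and $\nu$ is $\alpha$-spanning, then Theorem~\ref{thm:proj} gives
\[\dim_H\pi_{e^\perp}(E)\geq\Psi(\alpha,t)\quad\text{for $\nu$-almost every }e\,,\]
where $\pi_{e^\perp}$ is the orthogonal projection onto $e^\perp$. Both bounds are sharp for all $n$, $\alpha$ and $t$ (Theorem~\ref{thm:sharp}).

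For $n=2$ these two bounds are due to Ren and Wang. For $n=3$ and $\alpha\leq1$, the middle term of $\Psi$ reads $t\leq\frac32\dim_H\cL-2\alpha$. These are the exponents in the Guth--Katz bound $N^{3/2}k^{-2}$ for the number of $k$-rich points of $N$ lines~\cite{GK}. As $\alpha\to0$, $\Psi$ tends to $\frac{n-1}{n}t$, the exponent of the multilinear Kakeya inequality~\cite{BCT}. Extending Bourgain's projection theorem~\cite{Bou}, He~\cite{He} showed that the second condition in~\eqref{eq:span} improves this exponent, for projections, by a small unspecified amount. For $\alpha\leq1$ and $\alpha\leq t\leq n-(n-1)\alpha$, our results show that the improvement is exactly $\alpha/n$.

Without the second condition in~\eqref{eq:span}, Cholak et al.~\cite{CCLLMS} proved that the sharp bound for these projections is $\min\{t,(t+\alpha)/2,\lceil\alpha\rceil\}$. This equals $\Psi$ when $\alpha>n-2$, and it is smaller whenever $\alpha\leq n-2$ and $t>\alpha$. Cs\"ornyei and Stull~\cite{CS} and Nie~\cite{Nie} treat Furstenberg sets of hyperplanes. Orponen and Shmerkin~\cite{OS2} and Cohen, Shmerkin, Wang and Zakharov~\cite{CSWZ} treat bundles of $k$-planes under a non-concentration hypothesis that is imposed locally. Our hypothesis, like He's, is global. We do not prove the Furstenberg set conjecture in $\R^n$.

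Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:approach} explains the method and states four technical lemmas, which are proved in the appendix. Section~\ref{sec:main} proves the main theorems, and Section~\ref{sec:future} lists open questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\geq2$ and $m=n-1$. Logarithms are to base $2$.

\subsection{Kolmogorov Complexity and Effective Dimensions}

We write $K(\cdot\,|\,\cdot)$ for conditional prefix-free Kolmogorov complexity, and $x\uhr r$ for the truncation of each coordinate of $x$ to $r$ binary places. The \emph{effective Hausdorff dimension} of $x$ and the \emph{mutual dimension}~\cite{CL} of $x$ and $y$ are
\[\dim(x)=\liminf_{r\to\infty}\frac{K(x\uhr r)}{r}\,,\qquad
\mdim(x:y)=\liminf_{r\to\infty}\frac{K(x\uhr r)-K(x\uhr r\,|\,y\uhr r)}{r}\,.\]
A superscript indicates an oracle, which may be a point. We will use the fact that $K^y(x\uhr u)\leq K(x\uhr u\,|\,y\uhr r)+O(\log r)$. All of our arguments relativize.

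\begin{thm}[J.~Lutz and N.~Lutz~\cite{LL}]\label{thm:pts}
For every $E\subseteq\R^k$,
\[\dim_HE=\min_{A\subseteq\N}\,\sup_{x\in E}\,\dim^A(x)\,.\]
\end{thm}

An oracle that attains the minimum is a \emph{Hausdorff oracle} for $E$.

\subsection{Normalized Complexity}

To avoid carrying error terms, we fix a nonprincipal ultrafilter on $\N$. Limits in $r$, and the notation $o(r)$, refer to this ultrafilter. A \emph{variable} is a sequence $X=(X^{(r)})$ of finite objects with descriptions of length $O(r)$. Define
\[H(X|Y)=\lim_r\frac{K(X^{(r)}|Y^{(r)})}{r}\,,\qquad I(X:Y|Z)=H(X|Z)-H(X|Y,Z)\,.\]
By symmetry of information, $H$ satisfies the chain rule exactly, and $I$ is symmetric and nonnegative. We say that $Y$ \emph{determines} $X$ if $H(X|Y)=0$. Two variables are \emph{equivalent} if each determines the other.

A \emph{real variable} $x$ is a sequence of vectors in a fixed $\R^k$, of norm at most $2^{o(r)}$. For $u\geq0$, the variable $x_u$ is the sequence of truncations $x^{(r)}\uhr\lfloor ur\rfloor$. For $u<0$ we put $x_u=x_0$. Then $H(x_0)=0$, and $H(x_v|x_u)\leq k(v-u)$ for $v\geq u$. If $x$ can be computed from $Y$ to within $2^{-ur+o(r)}$, then $Y$ determines $x_u$. In scaling factors such as $2^{ur}$ we suppress the rounding of $ur$ to an integer.

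A \emph{configuration} of height $h\in(0,1]$ consists of real variables $x\in\R$ and $a,b\in\R^m$, together with a variable $D$. We write $\ell=(a,b)$, $z=(x,ax+b)$, and
\[\cI=I(z_h:\ell_h|D)\,,\qquad M(u)=H(a_u|z_h,D)=H(\ell_u|z_h,D)\quad(0\leq u\leq h)\,.\]
Let $0<s\leq1$. The configuration is \emph{$s$-rich} if $H(x_u|\ell_h,D)\geq su$ for all $u\in[0,h]$. It is an \emph{$s$-joint} if, in addition, there are real variables $\ell^{(i)}=(a^{(i)},b^{(i)})$, $1\leq i\leq m$, whose lines pass through $z$, such that
\[H(x_u|\ell^{(i)}_h,D)\geq su\quad(0\leq u\leq h)\,,\qquad|\det(a^{(1)}-a,\ldots,a^{(m)}-a)|\geq2^{-o(r)}\,.\]

\section{Background and Approach}\label{sec:approach}

Imagine that $m=1$ and that every bit is either free or forced. Suppose that the bit of $a$ at precision $u$ is free given the point, and the bit of $x$ at precision $\tau$ is free given the line. Lines that meet at angle $2^{-ur}$ are $2^{-(u+\tau)r}$ apart after time $2^{-\tau r}$, so one expects the bit of $ax+b$ at precision $u+\tau$ to be free. The free precisions of $ax+b$ then contain a sumset. A lower bound on dimension is a lower bound on the Schnirelmann density of the free precisions, and Mann's theorem says that such densities add.

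We run this argument in each of the $m$ coordinates separately. It gains $s$ in a coordinate only from the first free bit of the slope onward, and there may be no such bit. The other lines at a joint fill this gap. In the basis $a^{(i)}-a$, the $i$th of them supplies the missing bits in the $i$th coordinate.

Several of these ideas have earlier sources. Arguments with sets of branching scales go back to Bourgain~\cite{Bou} and appear in work of Hochman~\cite{Hoc} and Orponen~\cite{Orp}. The local rule that two exponents add is a form of the $ABC$ theorem of Orponen and Shmerkin~\cite{OS1}. Our boxes are a version of the phase-space rectangles of Cohen, Pohoata and Zakharov~\cite{CPZ}. The passage from incidence bounds to complexity follows Cs\"ornyei and Stull~\cite{CS}. We know of no earlier use of Mann's theorem in this subject.

\subsection{Previous Work}

We use two theorems as black boxes. A nonempty set $P$ of dyadic $\delta$-squares is a \emph{$(\delta,t,C)$-set} if each dyadic square of side $\rho\in[\delta,1]$ contains at most $C\rho^t|P|$ of its members. A \emph{$\delta$-tube} is the union of the lines $L_{a,b}$ with $(a,b)$ in a dyadic $\delta$-square of $[-1,1]\times\R$. We identify the tube with that square.

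\begin{thm}[Ren and Wang~{\cite[Theorem 4.1]{RW}}]\label{thm:RW}
For all $\alpha\in(0,1]$, $t\in(0,2]$ and $\ve>0$ there is an $\eta>0$ such that the following holds for all sufficiently small dyadic $\delta$ and all $N$. Let $P$ be a $(\delta,t,\delta^{-\eta})$-set of squares in $[0,1]^2$. For each $p\in P$, let $T(p)$ be a $(\delta,\alpha,\delta^{-\eta})$-set of $N$ tubes that meet $p$. Then
\[\Big|\bigcup_{p\in P}T(p)\Big|\geq\delta^{-\min\{t,(t+\alpha)/2,1\}+\ve}N\,.\]
\end{thm}

\begin{thm}[Mann~\cite{Man}]\label{thm:Mann}
Let $X,Y\subseteq\N$ both contain $0$. Suppose that $|X\cap[1,k]|\geq\lambda k$ and $|Y\cap[1,k]|\geq\sigma k$ for $1\leq k\leq N$. Then
\[|(X+Y)\cap[1,N]|\geq\min\{1,\lambda+\sigma\}N\,.\]
\end{thm}

This finite form follows from the usual statement by adding to $X$ and $Y$ all integers greater than $N$.

\subsection{Technical Lemmas}

Fix a configuration, and write $a^i,b^i$ for the coordinates of $a,b$. For $p\in\R^m$ let $a_p=(a^1_{p_1},\ldots,a^m_{p_m})$, and let $p-\tau$ mean $p-\tau\one$, where $\one=(1,\ldots,1)$. For $\tau\in[0,h]$ and $p\in[0,h]^m$, define the \emph{box}
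\[B(\tau,p)=\Big(x_\tau,\ a_{p-\tau},\ \big((b^i+x_\tau a^i)_{p_i}\big)_{i\leq m}\Big)\,.\]
It describes the piece of the line of length $2^{-\tau r}$ around $z$, to precision $p_i$ in the $i$th coordinate. The next facts follow from the identity $b+x'a=(b+x''a)+(x'-x'')a$.

\begin{obs}\label{obs:box}
\begin{enumerate}
\item If $p\leq p'$ coordinatewise, then $B(\tau,p')$ determines $B(\tau,p)$.
\item If $\tau\leq\tau'$, then $(B(\tau,p),x_{\tau'})$ is equivalent to $(B(\tau',p),a_{p-\tau})$.
\item $B(\tau,p)$ is determined by $(\ell_h,x_\tau)$, and also by $(z_h,a_{p-\tau})$.
\end{enumerate}
\end{obs}

Given a step size $\omega>0$, the standard basis vector $e_i$, and $p'=p+\omega e_i\in[0,h]^m$, let
\[J(\tau,p,i)=I\big(B(\tau+\omega,p'):B(\tau,p')\,\big|\,B(\tau,p),D\big)\,.\]
This is the information shared by the point and the line after we zoom in on the box and look at coordinate $i$. The first lemma is the local addition rule.

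\begin{lem}\label{lem:cell}
Let $\ve>0$, let $\alpha,\sigma\in(\ve,1]$, and let $\tau\leq p_i$. Suppose that for all $u\in[0,\omega]$,
\[H(a^i_{p_i-\tau+u}|z_h,a_{p-\tau},D)\geq\alpha u-\tfrac{\ve^2\omega}{6}\,,\qquad
H(x_{\tau+u}|\ell_h,x_\tau,D)\geq\sigma u-\tfrac{\ve^2\omega}{6}\,.\]
Then $J(\tau,p,i)\geq(\min\{1,\alpha+\sigma\}-3\ve)\,\omega$.
\end{lem}

We will need a different $\tau$ at each precision $p$. Since $x$ may be correlated with the line, the resulting terms cannot be added by a single chain rule. The second lemma shows that they can be added nonetheless.

\begin{lem}\label{lem:potential}
Let $h$ be a multiple of $\omega$. There is a function $F:[0,h]^m\to[0,\cI]$, nondecreasing in each coordinate, such that
\[F(p+\omega e_i)-F(p)\geq J(\tau,p,i)\quad\text{for every }\tau\in\{0,\omega,\ldots,h-\omega\}\,.\]
\end{lem}

The third lemma is Mann's theorem with weights.

\begin{lem}\label{lem:weights}
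Let $Q,L$ be positive integers, let $\lambda,\sigma>0$, and let $P_k,R_k,Y_k\in\{0,\ldots,Q\}$ for $0\leq k<L$. Suppose that
\begin{enumerate}
\item $\sum_{l<k}P_l\geq\lambda Qk$ and $\sum_{l<k}R_l\geq\sigma Qk$ for every $k\leq L$;
\item $Y_{k'}\geq\min\{Q,P_k+R_l\}$ whenever $P_k,R_l>0$, $k'\in\{k+l,k+l+1\}$ and $k'<L$.
\end{enumerate}
Then $\sum_{k<L}(Y_k+1)\geq\min\{1,\lambda+\sigma\}QL$.
\end{lem}

Together these give our main tool. In its statement, coordinate $i$ of the slope carries no information before precision $u_i$, and coordinate $i$ of the point carries as much as possible after precision $v_i$.

\begin{lem}\label{lem:layers}
For every $s$-rich configuration there are nondecreasing $1$-Lipschitz functions $M_1,\ldots,M_m\geq0$ on $[0,h]$ with sum $M$, and numbers $0\leq u_i\leq v_i\leq h$ with $M_i(u_i)=0$, such that
\[\cI\geq\sum_{i=1}^m\big(M_i(v_i)+s(v_i-u_i)+h-v_i\big)\,.\]
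If the configuration is an $s$-joint, then we may take every $u_i=0$.
\end{lem}

\section{Main Theorems}\label{sec:main}

We first extract from Lemma~\ref{lem:layers} some inequalities that involve only $M$.

\begin{cor}\label{cor:scalar}
Let $j$ be an integer with $0\leq j<m$.
\begin{enumerate}
\item Every $s$-joint satisfies
\[\cI\geq\min_{0\leq v\leq h}\big\{M(v)+sv+(j+1)(h-v)\big\}+(m-j-1)sh\,.\]
In particular, $\cI\geq\psi(\alpha,s)h$ if $M(u)\geq\alpha u$ for all $u$.
\item Every $s$-joint satisfies $\cI\geq(1-s)M(h)+msh$.
\item If a configuration is $s$-rich with $s<1$, and $M(u)\geq(j+1-s)u$ for all $u$, then $\cI\geq(j+1)h$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $T_i$ be the $i$th summand in Lemma~\ref{lem:layers}. Since $M_i$ is $1$-Lipschitz,
\begin{equation}\label{eq:lip}
T_i\geq M_i(v)+h-v\quad\text{for every }v\geq v_i\,.
\end{equation}
If $u_i=0$, then also
\begin{equation}\label{eq:start}
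T_i=M_i(v_i)+(1-s)(h-v_i)+sh\,.
\end{equation}

For part 1, order the indices so that $v_1\leq\cdots\leq v_m$, and let $v=v_{j+1}$. Use~\eqref{eq:lip} for $i\leq j$. For $i=j+1$ we have $T_i=M_i(v)+sv+h-v$. For $i>j+1$, \eqref{eq:start} gives $T_i\geq M_i(v)+sh$. Adding these proves the inequality. The last claim is the case $j=\lceil\alpha\rceil-1$.

For part 2, \eqref{eq:start} and $M_i(h)\leq M_i(v_i)+h-v_i$ give $T_i\geq(1-s)M_i(h)+sh$.

For part 3, we have $M(u)>ju$ for all $u>0$, so at least $j+1$ indices have $u_i=0$. Choose $j+1$ of them, and let $v$ be the largest of their $v_i$. As in part 1, their summands total at least $\sum M_i(v)+sv+(j+1)(h-v)$. Every other summand is at least $M_i(h)\geq M_i(v)$, by~\eqref{eq:lip}. Hence $\cI\geq M(v)+sv+(j+1)(h-v)\geq(j+1)h$.
\end{proof}

\begin{thm}\label{thm:point}
Let $a,b\in\R^{n-1}$, $x\in\R$, $z=(x,ax+b)$ and $0<s\leq1$. Suppose that $\dim^{a,b}(x)\geq s$. Suppose also that $z$ lies on lines $L_{a^{(i)},b^{(i)}}$, $1\leq i\leq n-1$, such that $\dim^{a^{(i)},b^{(i)}}(x)\geq s$ and the vectors $a^{(i)}-a$ are linearly independent.
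\begin{enumerate}
\item If $\dim^z(a)\geq\alpha>0$, then $\mdim(z:(a,b))\geq\psi(\alpha,s)$.
\item Let $d=\dim(a,b)$. For every integer $j$ with $0\leq j\leq n-2$,
\[\dim(z)\geq s+\frac{\min\{d+s,\,2j+2\}+(n-2-j)s}{2}\,.\]
\item With the same $d$, $\ \dim(z)\geq s+\dfrac{(1-s)d+(n-1)s}{2-s}$.
\end{enumerate}
\end{thm}

\begin{proof}
The constant sequences $x,a,b$, with trivial $D$, form an $s$-joint of height $1$. It suffices to prove each bound for the limit along an arbitrary ultrafilter. Part 1 is Corollary~\ref{cor:scalar}(1).

Since $H(z_1)=\cI+H(x_1|\ell_1)\geq\cI+s$, the other parts are lower bounds on $\cI$. For part 3, combine $M(1)=H(\ell_1)-\cI\geq d-\cI$ with Corollary~\ref{cor:scalar}(2).

For part 2 we may assume $s<1$, by continuity. Let $v\in[0,1]$ minimize $M(v)-(j+1-s)v$. Corollary~\ref{cor:scalar}(1) gives
\begin{equation}\label{eq:first}
\cI\geq M(v)+sv+(j+1)(1-v)+(m-j-1)s\,.
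\end{equation}
If $v<1$, consider the configuration of height $1-v$ with abscissa $x$, line $\ell'=2^{vr}(\ell-\ell_v)$, and $D=\ell_v$. Given $\ell_v$, its point and line at precision $1-v$ are determined by $z_1$ and $\ell_1$, respectively. It is therefore $s$-rich, and its function $M'$ satisfies
\[M'(u)\geq M(v+u)-M(v)\geq(j+1-s)u\,.\]
Corollary~\ref{cor:scalar}(3) now gives $I(z_1:\ell_1|\ell_v)\geq(j+1)(1-v)$. This is also true when $v=1$. Hence
\[\cI=I(z_1:\ell_v)+I(z_1:\ell_1|\ell_v)\geq dv-M(v)+(j+1)(1-v)\,.\]
Adding this to~\eqref{eq:first} yields $2\cI\geq(d+s)v+(2j+2)(1-v)+(m-j-1)s$.
\end{proof}

Next we replace the fixed joint by a measure. The second condition in~\eqref{eq:span} implies that almost every direction is transverse to the hyperplane $\{x=0\}$. We therefore identify directions with slopes, and write $\ell(z,a)=(a,w-xa)$ for the line through $z=(x,w)$ with slope $a$.

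\begin{thm}\label{thm:ae}
Let $A$ be an oracle, let $\dim^A(z)\geq t>0$, and let $\nu$ be $\alpha$-spanning. Then for $\nu$-almost every $a$,
\[\mdim^A(z:\ell(z,a))\geq\Psi(\alpha,t)\quad\text{and}\quad\dim^A(\ell(z,a))\geq\alpha+\Psi(\alpha,t)\,.\]
\end{thm}

\begin{proof}
We suppress $A$. A dyadic cube of slopes of side $2^{-u}$ has measure $O(2^{-\alpha u})$. By counting short programs, the set of $a$ that violate
\begin{equation}\label{eq:slope}
K(a\uhr u\,|\,z\uhr r)\geq\alpha u-4\log r\quad\text{for all }u\leq r
\end{equation}
has measure $O(r^{-3})$. So almost every $a$ satisfies~\eqref{eq:slope} for all large $r$, and the second claim follows from the first by symmetry of information.

Suppose the first claim fails. By the Borel--Cantelli lemma there are $R$ and $\beta<\Psi(\alpha,t)$ such that, for infinitely many $r$, the slopes with $|a|\leq R$ and
\begin{equation}\label{eq:bad}
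K(z\uhr r)-K(z\uhr r\,|\,\ell(z,a)\uhr r)<\beta r
\end{equation}
have measure at least $r^{-2}$. Choose $\beta'$ with $\beta<\beta'<\Psi(\alpha,t)$, and put $s=t-\beta'>0$. The definition of $\Psi$ gives $\beta'<\psi(\alpha,s)$.

Fix such an $r$. Discard the slopes that violate~\eqref{eq:slope}. Sort the rest by the least $u\in\{0,\ldots,r\}$ that minimizes $K(x\uhr u\,|\,\ell(z,a)\uhr r)-su$. For large $r$, some value $u_r$ has a class of measure at least $r^{-3}/4$. By~\eqref{eq:span}, the directions within angle $r^{-4/\kappa}$ of any one hyperplane have measure $O(r^{-4})$. We can therefore choose $a^{(0)},\ldots,a^{(m)}$ successively in this class so that
\[|\det(a^{(1)}-a^{(0)},\ldots,a^{(m)}-a^{(0)})|\geq r^{-O(1)}\,.\]

Take an ultrafilter that contains the set of these $r$. Our choices define real variables $\ell^{(i)}=\ell(z,a^{(i)})$. Write $\ell=\ell^{(0)}$ and $\tau=\lim u_r/r$. For each $i$, the number $\tau$ minimizes $H(x_u|\ell^{(i)}_1)-su$ on $[0,1]$. In particular $H(x_\tau|\ell_1)\leq s\tau$, so
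\[I(z_\tau:\ell_1)=H(z_\tau)-H(x_\tau|\ell_1)\geq\beta'\tau\,.\]

Suppose $\tau<1$, which forces $s\leq1$. Let $z'=2^{\tau r}(z-z_\tau)$. Consider the lines through $z'$ with slopes $a^{(i)}$, with $D=z_\tau$ and height $1-\tau$. Given $z_\tau$, these lines at precision $1-\tau$ are determined by the $\ell_1^{(i)}$, and $z'_{1-\tau}$ is equivalent to $z_1$. By the choice of $\tau$ they form an $s$-joint, and by~\eqref{eq:slope} it has $M(u)\geq\alpha u$. Corollary~\ref{cor:scalar}(1) gives $I(z_1:\ell_1|z_\tau)\geq\beta'(1-\tau)$.

Whether or not $\tau<1$, it follows that $I(z_1:\ell_1)\geq\beta'$. This contradicts~\eqref{eq:bad}.
\end{proof}

\begin{thm}\label{thm:lines}
Let $0<\alpha\leq n-1$, let $E\subseteq\R^n$ satisfy $\dim_HE\geq t>0$, and let $\cL$ be a set of lines. Suppose that each $z\in E$ has an $\alpha$-spanning measure $\nu_z$ such that the line through $z$ in $\nu_z$-almost every direction belongs to $\cL$. Then
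\[\dim_H\cL\geq\alpha+\Psi(\alpha,t)\,.\]
\end{thm}

\begin{proof}
Let $A$ be a Hausdorff oracle for $\{(a,b):L_{a,b}\in\cL\}$, and let $0<t'<t$. By Theorem~\ref{thm:pts}, some $z\in E$ has $\dim^A(z)\geq t'$. By Theorem~\ref{thm:ae}, some line $L_{a,b}\in\cL$ has $\dim^A(a,b)\geq\alpha+\Psi(\alpha,t')$. Let $t'\to t$.
\end{proof}

\begin{thm}\label{thm:proj}
Let $0<\alpha\leq n-1$, let $E\subseteq\R^n$ be analytic with $\dim_HE\geq t>0$, and let $\nu$ be $\alpha$-spanning. Then $\dim_H\pi_{e^\perp}(E)\geq\Psi(\alpha,t)$ for $\nu$-almost every $e$.
\end{thm}

\begin{proof}
Let $0<t'<t$. Frostman's lemma gives a probability measure $\mu$ on a compact subset of $E$ that assigns mass $O(\rho^{t'})$ to balls of radius $\rho$. Let $Q_r(z)$ be the dyadic cube of side $2^{-r}$ that contains $z$, and let $A$ be an oracle for the numbers $\lceil-\log\mu(Q)\rceil$, where $Q$ is a dyadic cube. For every oracle $A'$, almost every $z$ and all large $r$,
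\begin{equation}\label{eq:typical}
K^A(z\uhr r)-O(\log r)\leq-\log\mu(Q_r(z))\leq K^{A'}(z\uhr r)+2\log r\,.
\end{equation}
The first inequality is the Kraft--Chaitin theorem. The second follows from Kraft's inequality and the Borel--Cantelli lemma. Taking $A'=A$ shows that $\dim^A(z)\geq t'$ for almost every $z$.

By Theorem~\ref{thm:ae} and Fubini's theorem, $\nu$-almost every $a$ has the property that $\mdim^A(z:\ell(z,a))\geq\Psi(\alpha,t')$ for $\mu$-almost every $z$. Fix such an $a$. The map $b(x,w)=w-xa$ is the orthogonal projection along this direction, followed by a linear isomorphism. Let $A'$ be the join of $A$, $a$, and a Hausdorff oracle for $b(E)$. Then
\[K^{A'}(z\uhr r)\leq K^{A'}(b(z)\uhr r)+K^A(z\uhr r\,|\,\ell(z,a)\uhr r)+O(\log r)\,.\]
With~\eqref{eq:typical}, this gives $\dim^{A'}(b(z))\geq\mdim^A(z:\ell(z,a))$ for almost every $z$. Hence $\dim_Hb(E)\geq\Psi(\alpha,t')$. Let $t'\to t$ along a sequence.
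\end{proof}

\begin{thm}\label{thm:sharp}
Let $0<\alpha\leq n-1$, $0<t\leq n$ and $0<\ve<1$. There are a compact set $E$ with $\dim_HE\geq t$ and an $\alpha$-spanning measure $\nu$ with the following properties.
\begin{enumerate}
\item $\dim_H\pi_{e^\perp}(E)\leq\Psi(\alpha,t)+m\ve$ for every $e$ in the support of $\nu$.
\item The lines that meet $E$ and have direction in the support of $\nu$ form a set of dimension at most $\alpha+\Psi(\alpha,t)+2m\ve$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $r_k=k!$. For $0<\gamma\leq1$, let $G(\gamma)$ consist of the numbers in $[0,1]$ that have a binary expansion vanishing at all positions in $\bigcup_k(\gamma r_k,r_k]$. Choosing the other digits at random gives a measure that assigns mass $O(\rho^{\gamma'})$ to intervals of length $\rho$, for every $\gamma'<\gamma$. Every point of $G(\gamma)$ is within $2^{-r_k}$ of $2^{-\lfloor\gamma r_k\rfloor}\Z$.

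Let $j=\lceil\alpha\rceil-1$. Put $\theta_i=1$ for $i\leq j$, $\theta_{j+1}=\min\{1,\alpha-j+\ve\}$, and $\theta_i=\ve$ for $j+1<i\leq m$. Let $\nu$ be the product measure on the slopes $\prod_iG(\theta_i)$. It satisfies the first condition in~\eqref{eq:span}, because either $\sum\theta_i>\alpha$ or it is Lebesgue measure. It satisfies the second because every $\theta_i$ is positive.

If $t\leq\alpha$, then $\Psi(\alpha,t)=t$, and $E=G(t/n)^n$ works. Otherwise choose $s\in(0,1]$ with $s+\psi(\alpha,s)=t$, so that $\Psi(\alpha,t)=\psi(\alpha,s)$. Let $\beta_i=\min\{1,\theta_i+s\}$ and $E=G(s)\times\prod_iG(\beta_i)$. Then
\[\psi(\alpha,s)\leq\textstyle\sum_i\beta_i\leq\psi(\alpha,s)+m\ve\,,\]
so $\dim_HE\geq t$. For $(x,w)\in E$ and $a$ in the support of $\nu$, the number $w^i-xa^i$ is within $3\cdot2^{-r_k}$ of $2^{-\lfloor\beta_ir_k\rfloor}\Z$. So the intercepts are covered by $O(2^{r_k\sum\beta_i})$ cubes of side $2^{-r_k}$, and the pairs $(a,b)$ by $O(2^{r_k\sum(\theta_i+\beta_i)})$ such cubes. Both claims follow.
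\end{proof}

\section{Future Directions}\label{sec:future}

Three questions stand out. The first concerns lines in every direction. For $d=n-1$, Theorem~\ref{thm:point}(3) gives $s+\frac{n-1}{2-s}$, which is less than the conjectured exponent when $0<s<1$. The loss comes from the coordinates with $v_i<h$ in Lemma~\ref{lem:layers}, and our argument makes no use of the fact that the slopes are distinct. \emph{Does every joint as in Theorem~\ref{thm:point} with $\dim(a)=n-1$ satisfy $\dim(z)\geq\frac{n-1}{2}+\frac{n+1}{2}s$?}

Second, the lines through a point may lie in a hyperplane that turns as the point moves. \emph{Can this rotation take the place of the other lines at a joint?} Positive answers to these two questions would be a large step toward the Furstenberg set conjecture in $\R^n$.

Third, He's theorem covers projections of every rank, while ours covers rank $n-1$. \emph{What is the sharp form of Theorem~\ref{thm:proj} for projections onto $k$-planes?}

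\clearpage
\appendix
\section{Technical Appendix}
\renewcommand\thethm{\thesection.\arabic{thm}}
\setcounter{thm}{0}

\subsection{Two Planar Estimates}

We begin by translating Theorem~\ref{thm:RW} into our notation.

\begin{lem}\label{lem:transfer}
Let $m=1$, $\alpha\in(0,1]$ and $t\in(0,2]$. If $H(z_u|D)\geq tu$ and $M(u)\geq\alpha u$ for all $u\in[0,h]$, then $\cI\geq\min\{t,(t+\alpha)/2,1\}h$.
\end{lem}

\begin{proof}
All complexities in this proof are conditional on $D$. After scaling the axes by factors $2^{-o(r)}$ and translating, we may assume that $z\in[0,1)^2$ and $|a|<1$. Fix a large integer $k$, and call $0,h/k,\ldots,h$ the \emph{levels}. For each $r$, let $\delta=2^{-\lfloor hr\rfloor}$, and regard $z_h$ as a $\delta$-square and $\ell_h$ as a $\delta$-tube. For a square or tube $p$, let $p_u$ be its dyadic ancestor at level $u$.

For a $\delta$-square $p$ in $[0,1]^2$, let $T(p)$ be the set of tubes $T$ that meet $p$ and satisfy
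\[K(T)\leq K(\ell_h)\quad\text{and}\quad K(T|T_u,p)\leq K(\ell_h|\ell_u,z_h)\ \text{ for each level }u\,.\]
These sets can be enumerated uniformly in $p$ from $O(k\log r)$ bits of advice. Since $\ell_h\in T(z_h)$, we have $|T(z_h)|\geq N$ for some integer $N=2^{K(\ell_h|z_h)-o(r)}$. Let $P$ be the set of squares $p$ that satisfy
\[|T(p)|\geq N\quad\text{and}\quad K(p|p_u)\leq K(z_h|z_u)\ \text{ for each level }u\,.\]
This set can be enumerated from $O(r^{1/2})$ bits of advice, if $N$ is chosen to be a power of $2$, and it contains $z_h$. Hence $|P|\geq2^{K(z_h)-o(r)}$.

By counting programs and using symmetry of information, a square at level $u$ contains at most
\[2^{K(z_h|z_u)+1}\leq|P|\,2^{-K(z_u)+o(r)}\leq|P|\,2^{-tur+o(r)}\]
members of $P$. So $P$ is a $(\delta,t,\delta^{-3/k})$-set. In the same way, a square at level $u$ contains at most $N2^{-\alpha ur+o(r)}$ members of $T(p)$, so any $N$ members of $T(p)$ form a $(\delta,\alpha,\delta^{-3/k})$-set. The union of the sets $T(p)$ has at most $2^{K(\ell_h)+1}$ members. Given $\ve>0$, Theorem~\ref{thm:RW} with $k$ large now yields
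\[H(\ell_h|D)\geq H(\ell_h|z_h,D)+(\min\{t,(t+\alpha)/2,1\}-\ve)h\,.\qedhere\]
\end{proof}

\begin{lem}\label{lem:plane}
Let $m=1$ and $\alpha,\sigma\in(0,1]$. If a configuration is $\sigma$-rich and $M(u)\geq\alpha u$ for all $u$, then $\cI\geq\min\{1,\alpha+\sigma\}h$.
\end{lem}

\begin{proof}
Let $\gamma$ be the infimum of $I(z_u:\ell_u|D)/u$ over $u\in(0,h]$. Then
\[H(z_u|D)\geq I(z_u:\ell_u|D)+H(x_u|\ell_h,D)\geq(\gamma+\sigma)u\,.\]
Lemma~\ref{lem:transfer} therefore applies, with $t=\gamma+\sigma$, at every height in $(0,h]$. It gives $\gamma\geq\min\{\gamma+\sigma,(\gamma+\sigma+\alpha)/2,1\}$. Since $\sigma>0$, it follows that $\gamma\geq\min\{\alpha+\sigma,1\}$.
\end{proof}

\subsection{Zooming In on a Box}

\begin{proof}[Proof of Lemma~\ref{lem:cell}]
Let $f(u)$ and $g(u)$ be the two complexities in the hypothesis. Choose $u_1,u_2\in[0,\omega]$ minimizing $f(u)-(\alpha-\ve)u$ and $g(u)-(\sigma-\ve)u$, respectively. Both minima are at most $0$, so the hypothesis gives $u_1,u_2\leq\ve\omega/6$. Put
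\[y=p_i-\tau+u_1\,,\quad\tau'=\tau+u_2\,,\quad h'=\omega-u_1-u_2\,,\quad c=b^i+x_{\tau'}a^i\,.\]
Define a planar configuration of height $h'$ by
\[x'=2^{\tau'r}(x-x_{\tau'})\,,\quad a'=2^{yr}(a^i-a^i_y)\,,\quad b'=2^{\tau'r}2^{yr}(c-c_{\tau'+y})\,,\]
and $D'=(D,B(\tau,p),x_{\tau'},a^i_y,c_{\tau'+y})$. Its ordinate is
\[a'x'+b'=2^{\tau'r}2^{yr}\big(a^ix+b^i-c_{\tau'+y}-(x-x_{\tau'})a^i_y\big)\,.\]
Note that $\tau'+y+h'=p_i+\omega$. It follows that, given $D'$, the point $z'_{h'}$ is determined by $B(\tau+\omega,p')$, and the line $\ell'_{h'}$ is determined by $B(\tau,p')$.

By Observation~\ref{obs:box}(3), the pair $(z'_{h'},D')$ is determined by $(z_h,a_{p-\tau},a^i_y,D)$, and the pair $(\ell'_{h'},D')$ is determined by $(\ell_h,x_{\tau'},D)$. So for $u\in[0,h']$,
\begin{align*}
H(a'_u|z'_{h'},D')&\geq f(u_1+u)-f(u_1)\geq(\alpha-\ve)u\,,\\
H(x'_u|\ell'_{h'},D')&\geq g(u_2+u)-g(u_2)\geq(\sigma-\ve)u\,.
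\end{align*}
Lemma~\ref{lem:plane} now gives
\begin{align*}
(\min\{1,\alpha+\sigma\}-2\ve)h'&\leq I\big(B(\tau+\omega,p'):B(\tau,p')\,\big|\,D'\big)\\
&\leq J(\tau,p,i)+H(D'|B(\tau,p),D)\,.
\end{align*}
The last term is at most $u_2+u_1+(u_1+u_2)$. Since $3(u_1+u_2)\leq\ve\omega$, the lemma follows.
\end{proof}

\subsection{Adding Information Across Precisions}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
Everything below is conditional on $D$, and $\tau$ ranges over $\{0,\omega,\ldots,h-\omega\}$. Define
\[F(p)=H(B(h,p))-\sum_\tau H(x_{\tau+\omega}|B(\tau,p))\,.\]
By Observation~\ref{obs:box}(1), $F$ is nondecreasing. The box $B(\tau,0)$ is equivalent to $x_\tau$, so $F(0)=0$. The box $B(h,h\one)$ is equivalent to $z_h$, and by Observation~\ref{obs:box}(3),
\[\sum_\tau H(x_{\tau+\omega}|B(\tau,h\one))\geq\sum_\tau H(x_{\tau+\omega}|\ell_h,x_\tau)=H(z_h|\ell_h)\,.\]
Hence $F(h\one)\leq\cI$.

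Now fix $p$ and $p'=p+\omega e_i$. Write $B_\tau=B(\tau,p)$, $B'_\tau=B(\tau,p')$, and
\[U(\tau)=H(B'_{\tau+\omega}|B_\tau,x_{\tau+\omega})\,,\qquad V(\tau)=I(x_{\tau+\omega}:B'_\tau|B_\tau)\,.\]
The box $B'_{\tau+\omega}$ contains $x_{\tau+\omega}$ and is determined by $(B'_\tau,x_{\tau+\omega})$. So the chain rule gives $J(\tau,p,i)=V(\tau)+U(\tau)$. Also,
\begin{equation}\label{eq:increment}
F(p')-F(p)=H(B'_h|B_h)+\sum_\tau V(\tau)\,.
\end{equation}

We claim that $U(\tau)\leq V(\tau')+U(\tau')$ whenever $\tau'=\tau+\omega<h$. Let $Z=a^i_{p_i-\tau}$, which is part of both $B_\tau$ and $B'_{\tau'}$. Since $(B_\tau,x_{\tau'})$ determines $B_{\tau'}$,
\[U(\tau)\leq H(B'_{\tau'}|B_{\tau'},Z)=I(x_{\tau'+\omega}:B'_{\tau'}|B_{\tau'},Z)+H(B'_{\tau'}|B_{\tau'},Z,x_{\tau'+\omega})\,.\]
The first term on the right is at most $V(\tau')$, because $Z$ is part of $B'_{\tau'}$. The pair $(B_{\tau'},Z)$ contains $a_{p'-\tau'}$. So by Observation~\ref{obs:box}(2), this pair and $B'_{\tau'+\omega}$ together determine $B'_{\tau'}$. The second term is therefore at most $U(\tau')$, which proves the claim.

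Iterating the claim, and using $U(h-\omega)\leq H(B'_h|B_h)$, shows that $J(\tau,p,i)$ is at most the right side of~\eqref{eq:increment}.
\end{proof}

\subsection{Mann's Theorem with Weights}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Let $X$ consist of the integers $Qk+e$ with $k<L$, $P_k>0$ and $0\leq e\leq P_k$. Define $X'$ from $R$ in the same way. Both sets contain $0$. For $k<L$ and $1\leq e\leq Q$,
\[|X\cap[1,Qk+e]|\geq\sum_{l<k}P_l+\min\{e,P_k\}\geq\Big(1-\frac eQ\Big)\sum_{l<k}P_l+\frac eQ\sum_{l\leq k}P_l\geq\lambda(Qk+e)\,.\]
The same bound holds for $X'$, with $\sigma$ in place of $\lambda$. By Theorem~\ref{thm:Mann}, $X+X'$ has at least $\min\{1,\lambda+\sigma\}QL$ elements in $[1,QL]$.

Each of these elements has the form $Q(k+l)+e$, where $P_k,R_l>0$ and $0\leq e\leq P_k+R_l$. If $1\leq e\leq Q$, then $e\leq Y_{k+l}$. If $e>Q$, then $Y_{k+l+1}=Q$. So for each $k'<L$, the interval $(Qk',Q(k'+1)]$ contains at most $Y_{k'}+1$ of them, where the extra element is the right endpoint.
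\end{proof}

\subsection{Proof of Lemma~\ref{lem:layers}}

Let $Q$ be a large integer, $\ve=1/Q$ and $\eta=\ve^2$. We prove the lemma with an error $O(\ve)$, where the implied constants depend only on $m$, and then pass to a limit.

\paragraph{Step 1: Choosing coordinates.}
If the configuration is an $s$-joint, let $G$ be the matrix whose $i$th column is $(a^{(i)}-a)_{2\eta}$. Otherwise let $G$ be the identity. In both cases $G$ and $G^{-1}$ have norm at most $2^{o(r)}$. Adjoin $G$ and $a_{2\eta}$ to $D$, and apply $G^{-1}$ to the last $m$ coordinates of $\R^n$. The adjoined variables have normalized complexity $O(\ve^2)$. So $\cI$, $M$, and the complexities in the definitions of $s$-rich and $s$-joint change by $O(\ve^2)$. From now on $D$ determines $a_{2\eta}$, and for a joint
\begin{equation}\label{eq:frame}
a^{(i)}-a=e_i+O(2^{-2\eta r+o(r)})\,.
\end{equation}

\paragraph{Step 2: Choosing a grid.}
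Define the Lipschitz functions
\[\Phi(p)=H(a_p|z_h,D)\,,\qquad S(\tau)=H(x_\tau|\ell_h,D)\,.\]
Their partial derivatives lie in $[0,1]$. Let $\omega\leq\eta$ be a small number of which $h$ is a multiple, and let $N$ be the largest integer with $\eta+(N+1)\omega\leq h$.

Call $p\in[0,h-2\omega]^m$ \emph{good} if $\Phi$ is differentiable at $p$ and
\[|\Phi(p+y)-\Phi(p)-\nabla\Phi(p)\cdot y|\leq\ve^2\omega/12\quad\text{for all }y\in[0,2\omega]^m\,.\]
By Rademacher's theorem, the measure of the set of points that are not good tends to $0$ with $\omega$. Averaging over $c\in[0,\eta]^m$ shows that, for small $\omega$, there is a $c$ such that $c+k\omega\one$ is good for all but $\ve^2N$ indices $k<N$. Fix this $c$.

Let $\sigma_l$ be the mean of $S'$ on $[l\omega,(l+1)\omega]$. Call $l$ \emph{good} if the integral of $|S'-\sigma_l|$ over this interval is at most $\ve^2\omega/6$. As $\omega\to0$, the step function with values $\sigma_l$ converges to $S'$ in $L^1$. So for small $\omega$, all but $\ve^2N$ indices $l<N$ are good.

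Put $P^i_k=\lfloor Q\,\partial_i\Phi(c+k\omega\one)\rfloor$ if $c+k\omega\one$ is good and this integer is at least $2$. Otherwise put $P^i_k=0$. Define $R_l$ from $\lfloor Q\sigma_l\rfloor$ in the same way. Let $M_i^\ve$ be the continuous function that vanishes at $0$, has slope $P^i_k/Q$ on $[k\omega,(k+1)\omega]$ for $k<N$, and is constant afterward. Summing increments of $\Phi$ and $S$ along the grid gives
\begin{equation}\label{eq:sums}
\sum_iM_i^\ve=M+O(\ve)\,,\qquad\frac{\omega}{Q}\sum_{l<k}R_l\geq(s-2\ve)k\omega-O(\ve^2)\quad(k\leq N)\,.
\end{equation}

\paragraph{Step 3: The sumset condition.}
The points
\[p(k,i)=c+\omega(k\one+e_1+\cdots+e_{i-1})\qquad(0\leq k<N,\ 1\leq i\leq m+1)\]
form an increasing path, with $p(k,m+1)=p(k+1,1)$. Let $F$ be given by Lemma~\ref{lem:potential}, and put $\Delta^i_k=F(p(k,i+1))-F(p(k,i))\geq0$. Then
\begin{equation}\label{eq:total}
\sum_{i,k}\Delta^i_k\leq\cI\,.
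\end{equation}

Suppose that $P^i_k,R_l>0$, and let $k'\in\{k+l,k+l+1\}$ with $k'<N$. Take $\tau=l\omega$ and $p=p(k',i)$. The segment from $p-\tau$ to $p-\tau+\omega e_i$ lies in $c+k\omega\one+[0,2\omega]^m$. By Step 2, the hypotheses of Lemma~\ref{lem:cell} hold with $\alpha=P^i_k/Q$ and $\sigma=R_l/Q$. Hence
\[\Delta^i_{k'}\geq J(\tau,p,i)\geq\big(\min\{Q,P^i_k+R_l\}-3\big)\omega/Q\,.\]
The integers $Y^i_{k'}=\min\{Q,\lfloor Q\Delta^i_{k'}/\omega\rfloor+3\}$ therefore satisfy $Y^i_{k'}\geq\min\{Q,P^i_k+R_l\}$.

\paragraph{Step 4: Applying Mann's theorem.}
Let $s'=s-3\ve$, which is positive for large $Q$. Let $l_0\in\{0,\ldots,N\}$ minimize $\sum_{l<l_0}R_l-s'Ql_0$. By~\eqref{eq:sums}, $l_0\omega=O(\ve)$. Every initial segment of the sequence $R_{l_0},\ldots,R_{N-1}$ has mean at least $s'Q$.

Fix $i$. For $\lambda\in\{\ve,2\ve,\ldots,1\}$, let $k_\lambda$ be the largest $k\in\{0,\ldots,N-l_0\}$ that minimizes $\sum_{k'<k}P^i_{k'}-\lambda Qk$. These indices are nondecreasing in $\lambda$, and $k_1=N-l_0$. Consider the block $k_\lambda\leq k<k_{\lambda+\ve}$, of length $L$. On every initial segment of this block $P^i$ has mean at least $\lambda Q$, and on the whole block it has mean at most $(\lambda+\ve)Q$. Apply Lemma~\ref{lem:weights} to $P^i$, $R$ and $Y^i$, shifted by $k_\lambda$, $l_0$ and $k_\lambda+l_0$, respectively. It gives
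\[\sum_{k_\lambda\leq k<k_{\lambda+\ve}}\Delta^i_{k+l_0}\geq(\min\{1,\lambda+s\}-7\ve)L\omega\,.\]
If $\lambda\leq1-s$, the right side is at least the increase of $M_i^\ve$ over the block, plus $(s-8\ve)L\omega$. If $\lambda>1-s$, it equals $(1-7\ve)L\omega$.

Let $\lambda^*$ be the least $\lambda$ that exceeds $1-s$. Put $u_i=k_\ve\omega$ and $v_i=k_{\lambda^*}\omega$. Then $M_i^\ve(u_i)\leq\ve$, and summing over the blocks gives
\begin{equation}\label{eq:late}
\sum_{k\omega\geq u_i}\Delta^i_k\geq M_i^\ve(v_i)+s(v_i-u_i)+h-v_i-O(\ve)\,.
\end{equation}

\paragraph{Step 5: Using the joint.}
Suppose the configuration is an $s$-joint. Let $p=p(k,i)$, $p'=p(k,i+1)$ and $\tau=k\omega$. Every coordinate of $p$ and $p'$ lies in $[\tau,\tau+2\eta]$, so $D$ determines $a_{p'-\tau}$. By Observation~\ref{obs:box}(2), the pair $(B(\tau+\omega,p'),D)$ determines $B(\tau,p')$. Thus
\[\Delta^i_k\geq J(\tau,p,i)=H(B(\tau,p')|B(\tau,p),D)\,.\]
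Since $ax+b=a^{(i)}x+b^{(i)}$, equation~\eqref{eq:frame} gives
\[b+x_\tau a=b^{(i)}+x_\tau a^{(i)}+(x-x_\tau)e_i+O(2^{-(\tau+2\eta)r+o(r)})\,.\]
Given $\ell^{(i)}_h$ and $D$, the boxes $B(\tau,p)$ and $B(\tau,p')$ are therefore equivalent to $x_{p_i}$ and $x_{p_i+\omega}$, respectively. Hence
\[\Delta^i_k\geq H(x_{c_i+(k+1)\omega}\,|\,x_{c_i+k\omega},\ell^{(i)}_h,D)\,.\]
These terms telescope, and $c_i\leq\ve^2$. So
\begin{equation}\label{eq:early}
\sum_{k\omega<u_i}\Delta^i_k\geq su_i-O(\ve)\,.
\end{equation}

\paragraph{Step 6: Passing to the limit.}
Sum~\eqref{eq:late} over $i$ and use~\eqref{eq:total}. This gives the inequality of the lemma for the functions $M_i^\ve$, with error $O(\ve)$. For a joint, adding~\eqref{eq:early} replaces $s(v_i-u_i)$ by $sv_i$. Now let $Q\to\infty$ along a subsequence on which the numbers $u_i,v_i$ converge and the $1$-Lipschitz functions $M_i^\ve$ converge uniformly. By~\eqref{eq:sums} the limits $M_i$ have sum $M$, and they satisfy $M_i(u_i)=0$. \qed

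\end{document}
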